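# Confluent Corrections to Ising Scaling in High Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the leading correction to mean-field scaling for the susceptibility of the nearest-neighbour Ising model above the upper critical dimension. With $\tau$ the reduced temperature, the term that follows $\Gamma\tau^{-1}$ is $B\tau^{-1/2}$ with $B<0$ in five dimensions and $B\ln\tau$ with $B>0$ in six. It is bounded in seven or more dimensions. The amplitude $B$ is given exactly in terms of leading amplitudes. The proof combines random currents with a transfer operator for high-temperature paths and needs no small parameter.

## 1 Introduction

For $d>4$ the Ising susceptibility diverges like $\tau^{-1}$, where $\tau=1-\beta/\beta_c$. The renormalization group [1] predicts a confluent correction of relative order $\tau^{\theta}$, with $\theta=(d-4)/2$ and an extra logarithm at $d=6$. This prediction has been tested by series analysis [2, 3]. Berche et al. [4] tested it with extended-scaling fits to Monte Carlo data, and reported numerical evidence for the six-dimensional logarithm.

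Rigorous work has concerned the leading term. Aizenman [5] proved that $\chi\asymp\tau^{-1}$. Panis [6] proved that $\tau\chi$ converges, without a rate. The lace expansion [7] applies to the nearest-neighbour model only when $d$ is large. For self-avoiding walk it gives power-law upper bounds on the corrections for $d\ge5$ [8]. We know of no earlier proof of the order, or even of the presence, of the confluent correction for the Ising model.

Here we prove the square-root and logarithmic corrections fitted in [4] and determine their amplitudes. Section 2 states the result and the published facts that we use. Section 3 develops two expansions, which Section 4 applies to the susceptibility. Section 5 concludes.

## 2 Corrections to scaling in high dimensions

Consider the zero-field nearest-neighbour model on $\mathbb Z^d$, with $d\ge5$ and $\beta_c/2\le\beta<\beta_c$. Write $G(x,y)=G(y-x)=\langle\sigma_x\sigma_y\rangle$, let $U_4$ be the connected four-point function, and put
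$$
\chi=\sum_xG(x),\qquad \xi^2=\frac1{2d\chi}\sum_x|x|^2G(x),\qquad \chi_4=\sum_{x,y,z}U_4(0,x,y,z).
$$
Our $\chi$ is the reduced susceptibility, written $\chi/\beta$ in [4]. A dot denotes $\partial_\beta$. We also use
$$
P=\dot\chi/\chi^2,\qquad \mathcal T=(G*G*G)(0).
$$

**Theorem.** *For $d\ge5$ the limits*
$$
\Gamma=\lim_{\tau\to0}\tau\chi,\qquad \xi_0=\lim_{\tau\to0}\tau^{1/2}\xi,\qquad u=-\lim_{\tau\to0}\chi_4/\chi^4
$$
*exist in $(0,\infty)$. With $\lambda_0=u\Gamma^2\xi_0^{-d}$,*
$$
\chi=\Gamma\tau^{-1}-\frac{\Gamma\lambda_0}{48\pi^2}\,\tau^{-1/2}+o(\tau^{-1/2})\qquad\text{for }d=5,\tag{2.1}
$$
$$
\chi=\Gamma\tau^{-1}+\frac{\Gamma\lambda_0}{256\pi^3}\,\ln\tau+o(|\ln\tau|)\qquad\text{for }d=6,\tag{2.2}
$$
$$
\chi=\Gamma\tau^{-1}+O(1)\qquad\text{for }d\ge7.\tag{2.3}
$$
*Moreover, for $d=5$ and $d=6$,*
$$
\partial_\beta^2\,\chi^{-1}=(1+o(1))\,uP^2\mathcal T.\tag{2.4}
$$

The constant $\lambda_0$ is the amplitude of the renormalized coupling, since $-\chi_4/(\chi^2\xi^d)\sim\lambda_0\tau^{\theta}$. Equation (2.4) is the formula suggested by one-loop perturbation theory. It holds here although the Ising coupling is not weak.

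We write $\lesssim$ for inequality up to a constant depending only on $d$, and $\Lambda_r(x)$ for the box of radius $r$ about $x$. Put
$$
[x]=1+|x|,\qquad g(x)=[x]^{2-d},\qquad g_\tau(x)=g(x)e^{-c\sqrt\tau|x|}.
$$
Besides the Griffiths and Lebowitz inequalities, the Lee–Yang theorem and the switching lemma, we use the following results.

**(a)** $\chi\asymp\tau^{-1}$ [5], and $\hat G(k)\lesssim|k|^{-2}$ on $[-\pi,\pi]^d$ [9].

**(b)** $G\lesssim g_\tau$ for some $c>0$ [10].

**(c)** The magnetization in a small field $H$ satisfies $M(\beta,H)\lesssim H^{1/3}$ for $\beta\le\beta_c$ [11].

**(d)** Random currents are mixing ([12], in the form stated in Section 2 of [6]). Let $\mathbf P^{xy}$ be the law of a current with sources $x,y$. Given $n$ and $\epsilon>0$, there is $N$ such that
$$
|\mathbf P^{0y}[\mathcal A\cap\mathcal B]-\mathbf P^{0y}[\mathcal A]\,\mathbf P^{0y}[\mathcal B]|\le\epsilon,\qquad
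|\mathbf P^{0y}[\mathcal A]-\mathbf P^{0y'}[\mathcal A]|\le\epsilon .
$$
This holds for all $\beta\le\beta_c$ close enough to $\beta_c$, all $y,y'\notin\Lambda_N$, all events $\mathcal A$ depending on $\Lambda_n$, and all events $\mathcal B$ depending on the exterior of $\Lambda_N$. By left-continuity in $\beta$, the probability $\mathbf P^{0y}[\mathcal A]$ has a limit as $\tau\to0$ and $|y|\to\infty$ in any manner.

The following elementary estimates for $d\ge5$ are used throughout:
$$
\begin{gathered}
g^2*[\cdot]^{s-d}\lesssim[\cdot]^{s-d}\ \ (0\le s<d),\qquad g*g\lesssim[\cdot]^{4-d},\qquad g*[\cdot]^{6-2d}\lesssim[\cdot]^{3-d},\\
g*[\cdot]^{9/2-2d}\lesssim g,\qquad \textstyle\sum_xg_\tau(x)\lesssim\chi,\qquad g_\tau*g\lesssim\chi\,g,\\
g_\tau(x-z)\,g_\tau(z-y)\lesssim g_\tau(x-y)\{g(x-z)+g(z-y)\}.
\end{gathered}\tag{2.5}
$$

## 3 The cluster and path expansions

Both expansions are derived in finite boxes with free boundary conditions. The bounds are uniform in the box and justify the infinite-volume limit.

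### 3.1 Clusters

For a finite set of sites $\mathcal C$, let $G_{\mathcal C}$ be the two-point function with $\mathcal C$ removed, taken to be zero if either argument lies in $\mathcal C$. Let $\chi_{\mathcal C}(v)=\sum_bG_{\mathcal C}(v,b)$. Define
$$
W(\mathcal C;x,a)=G(x,a)\;\mathbf P^{xa}\otimes\mathbf P^{\emptyset}\,[\text{the cluster of $x$ in $n_1+n_2$ is }\mathcal C].
$$
This factorizes as $W_0(\mathcal C;x,a)\,\zeta(\mathcal C)^2$. Here $W_0$ is the total weight of the admissible pairs of currents inside $\mathcal C$, and $\zeta(\mathcal C)=\langle\exp(-\beta\sum_e\sigma_e)\rangle$, where $e$ runs over the edges touching $\mathcal C$ and $\sigma_e$ is the product of the two spins on $e$.

For any ferromagnet, the switching lemma gives [5]
$$
\langle\sigma_x\sigma_y;\sigma_a\sigma_b\rangle=\sum_{\mathcal C}W(\mathcal C;x,a)\,G_{\mathcal C}(y,b)+(a\leftrightarrow b),\tag{3.1}
$$
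$$
U_4(x,a,y,b)=2\sum_{\mathcal C}W(\mathcal C;x,a)\{G_{\mathcal C}(y,b)-G(y,b)\},\tag{3.2}
$$
$$
\sum_{\mathcal C\ni c}W(\mathcal C;x,a)=G(x,c)\,G(c,a).\tag{3.3}
$$
Let $\mu$ be the probability measure $\mu(\mathcal C)=\chi^{-1}\sum_aW(\mathcal C;0,a)$. Then $\mu[c\in\mathcal C]=G(c)$. The two-point connectivity bound of [12, Appendix A] gives
$$
\mu[c,c'\in\mathcal C]\le\{G(c)+G(c')\}\,G(c-c')\lesssim g_\tau(c)\{g(c')+g(c'-c)\}.\tag{3.4}
$$

**Lemma 1.** *Modify the model by multiplying couplings by factors in $[0,1]$, and by splitting sites into several spins which share out the incident edges. Let $\varepsilon_x$ and $\varepsilon_y$ be products of two spins within bounded distance of $x$ and of $y$ respectively. Uniformly over all modifications,*
$$
|\partial_\beta\langle\varepsilon_x\rangle|\lesssim1,\qquad
0\le\langle\varepsilon_x;\varepsilon_y\rangle\lesssim g(x-y)^2,\qquad
|\partial_\beta\langle\varepsilon_x;\varepsilon_y\rangle|\lesssim[x-y]^{6-2d}.
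$$

*Proof.* By Griffiths' inequality, the modified two-point functions are at most $G$. Lebowitz' inequality then gives the second bound. Summing that bound gives the first, and in the same way $|\dot G_{\mathcal C}|\lesssim g*g$.

The quantity $\beta\partial_\beta\ln W_0$ is the mean total current in $\mathcal C$. Given which edges carry zero, odd or positive even current, each edge has bounded mean current, so $|\partial_\beta\ln W_0|\lesssim|\mathcal C|$. Switching off the edges touching $\mathcal C$ continuously and using the first bound gives $|\partial_\beta\ln\zeta|\lesssim|\mathcal C|$.

Now differentiate (3.1), and use (3.3) to sum the factor $|\mathcal C|$. Every term is $\lesssim g(x-y)\,(g*g)(x-y)$. ∎

### 3.2 Paths

We first make high-temperature graphs self-avoiding, by a decoration in the spirit of Fisher's [13]. Replace each site $x$ by a chain $(x,0),\dots,(x,2d)$ of rigid edges, with weight $t=1$. Attach the $2d$ lattice edges, with weight $t=\tanh\beta$, one each to $(x,1),\dots,(x,2d)$, in a translation-invariant way. The resulting graph has maximal degree three.

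We identify $x$ with the leaf $(x,0)$. In the arguments of $G$, $g$ and $[\cdot]$, a vertex stands for its site. A set of sites stands for all the vertices above it. Since each chain is a tree, subgraphs with prescribed odd vertices correspond bijectively to subgraphs of $\mathbb Z^d$ with the corresponding odd sites.

Let $Z_A$ be the total weight of the even subgraphs avoiding a finite vertex set $A$. A *state* is a pair $(A,q)$, and the vertex $q$ is its *tip*. Put $p(A,q)=0$ if $q\in A$, and otherwise
$$
p(A,q)=\frac{Z_{A\cup q}}{Z_A}=\Big(1+\sum_{\{q',q''\}}t_{qq'}t_{qq''}\,G_{A\cup q}(q',q'')\Big)^{-1}\in[\tfrac14,1],
$$
where the sum is over pairs of neighbours of $q$.

Write $\Delta_af(A,q)=f(A\cup a,q)-f(A,q)$. Restoring an edge $e$ changes an expectation $\langle F\rangle$ by $t_e\langle F;\sigma_e\rangle/(1+t_e\langle\sigma_e\rangle)$. Lemma 1 therefore gives
$$
|\dot p|\lesssim1,\qquad|\Delta_ap|\lesssim g(a-q)^2,\qquad|\Delta_a\dot p|\lesssim[a-q]^{6-2d}.\tag{3.5}
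$$

The transfer operator and its resolvent are
$$
\mathcal Lf(A,q)=p(A,q)\sum_{q'\sim q}t_{qq'}f(A\cup q,q'),\qquad R=\sum_{n\ge0}\mathcal L^n .
$$
Thus $Rf(A,q)=\sum_y\sum_{\gamma:q\to y}\rho_A(\gamma)f(A\cup\gamma^-,y)$. Here $\gamma^-$ is the path without its last vertex, and $\rho_A(\gamma)$ is the product of the step weights.

For a self-avoiding path $\gamma$ that avoids $A$,
$$
\rho_A(\gamma)\,p(A\cup\gamma^-,y)=t(\gamma)Z_{A\cup\gamma}/Z_A.\tag{3.6}
$$
This is the normalized weight of the subgraphs consisting of $\gamma$ and disjoint cycles. Its sum over $\gamma:q\to y$ is at most $G_A(q,y)$, with equality when $q$ and $y$ are leaves. Hence $\sum_{\gamma:q\to y}\rho_A(\gamma)\lesssim g_\tau(q-y)$, uniformly in $A$.

Cutting paths at intermediate vertices gives the *chain rule*: the paths from $q$ to $y$ that visit $c_1,\dots,c_m$ in this order have total weight $O(g_\tau(q-c_1)\cdots g_\tau(c_m-y))$. Also $R1\lesssim\chi$, so $h=R(1-\mathcal L)h$ for every bounded $h$.

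Let $\iota$ be the indicator that the tip is a leaf outside $A$, and $1_y$ the indicator that the tip lies above the site $y$. Put
$$
\phi=R\iota/\chi,\qquad\nu(f)=Rf(\emptyset,0)/\chi .
$$
Then $\phi(\mathcal C,v)=\chi_{\mathcal C}(v)/\chi$ for a site $v$, and $\nu(\iota)=1$.

For a vertex set $E$, let $f^E(A,q)=f(A\cup E,q)$, and let $\mathcal L^E,R^E$ be the operators built from $p^E$. If $h=Rf$, subtracting the equations for $h^E$ and $h$ gives
$$
h^E-h=R^E\{f^E-f+(\mathcal L^E-\mathcal L)h\}.\tag{3.7}
$$

For translation-invariant functions that vanish when $q\in A$, define
$$
\|f\|=\sup|f|+\sup\frac{|\Delta_af(A,q)|}{g(a-q)} .
$$
By (3.7), (3.5) and (2.5),
$$
|\Delta_aR(1_yf)(A,q)|\lesssim\|f\|\,g_\tau(q-y)\{g(a-q)+g(a-y)\}.\tag{3.8}
$$
Summing over $y$ gives $\|\phi\|\lesssim1$. From (3.5) we also have $\|\mathcal Lf\|+\|\dot{\mathcal L}f\|\lesssim\|f\|$.

### 3.3 Decoupling of distant points

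In this subsection $o(1)$ is a bounded quantity that tends to zero as $\tau\to0$ and the relevant distance tends to infinity.

For $z\sim0$, toggling the edge $\{0,z\}$ expresses $G(z,y)/G(0,y)$ as the $\mathbf P^{0y}$-expectation of a bounded local function. By (d) this ratio converges. The limit is one, because numerator and denominator both sum to $\chi$. So, for each fixed $z$,
$$
G(y+z)=G(y)+o(1)\,g_\tau(y).\tag{3.9}
$$

**Lemma 2.** *For fixed $(A,q)$, uniformly in $\|f\|\le1$,*
$$
R(1_yf)(A,q)=G(y-q)\,\phi(A,q)\,\nu(f)+o(1)\,g_\tau(y-q).
$$
*As $\tau\to0$, $\phi(A,q)$ converges. So does $\nu(f)$, if $f$ has bounded norm and converges pointwise.*

*Proof.* Write $f=p\tilde f$ with $\|\tilde f\|\lesssim1$, so that paths carry the weights (3.6). By the chain rule, restricting the first argument of $\tilde f$ to $\Lambda_r(y)$ costs $\{O(r^{4-d})+o(1)\}g_\tau(y-q)$.

Keeping only the last $k$ steps of the path costs a further $O_r(1/k)g_\tau(y-q)$. Indeed, the sum of length times weight over paths from $\Lambda_r(y)$ to $y$ is $O_r(1)$. It therefore suffices to let $\tilde f$ be the indicator of one of finitely many endings.

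Subgraphs are distributed as the odd edges of a current. So the sum then equals
$$
G(y-q)\;\mathbf P^{qy}[\mathcal A\cap\mathcal B]\;Z_\emptyset/Z_A .
$$
The event $\mathcal A$ says that the decorated subgraph avoids $A$ and has degree one at $q$. The event $\mathcal B$ says that it has degree one at the endpoint and ends as prescribed. These events are local, near $q$ and near $y$ respectively.

By (d), the coefficient of $G(y-q)$ tends to a product $\alpha(A,q)\,\alpha'(\tilde f)$, with $\alpha(\emptyset,0)=1$. Summing over $y$ at the state $(\emptyset,0)$ identifies $\alpha'(\tilde f)$ with $\nu(f)$, up to the errors above. Taking $f=\iota$ identifies $\alpha$ with $\lim\phi$. Finally let $k$, and then $r$, tend to infinity. ∎

By (3.8), Lemma 2 holds for arbitrary $A$ with the error term
$$
g_\tau(y-q)\Big\{o(1)+O\Big(\sum_{a\in A\setminus\Lambda_r(q)}\big(g(a-q)+g(a-y)\big)\Big)\Big\}.\tag{3.10}
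$$
Here $r$ is any fixed radius, and $o(1)$ depends on $r$ but not on $A$.

**Lemma 3.** *Let $F$ and $F'$ be bounded functions of finite sets of sites, which converge pointwise as $\tau\to0$ and satisfy $|\Delta_cF|+|\Delta_cF'|=O(g(c))$. There is a number $\bar\mu(F')$, independent of $F$, $w$ and $\beta$, such that*
$$
\mu\big[F(\mathcal C)\,1_{w\in\mathcal C}\,F'(\mathcal C-w)\big]=G(w)\,\mu[F]\,\bar\mu(F')+o(1)\,g_\tau(w).
$$

*Proof.* By (3.4), restricting the arguments of $F$ and $F'$ to $\Lambda_r$ costs $O(r^{4-d}+[w]^{4-d})g_\tau(w)$. By switching, the left side is
$$
G(w)\sum_a\frac{G(a-w)}{\chi}\;\mathbf E^{0w}\otimes\mathbf E^{wa}[FF'].
$$

We next localize the cluster, following the unique-crossing argument of [12]. Fix $x\in\{0,w\}$ and $r\ll L'\ll L$. Condition on the two decorated paths that join the sources, and let $\mathcal V$ be the set of sites they visit.

Away from $\mathcal V$, the currents are sourceless currents of two models of the kind in Lemma 1. Switching along their common edges shows that two sites $z,z'$ are connected off $\mathcal V$ with probability at most $G(z,z')^2$. So, except with probability $O_r(L'^{\,3-d})$, every site of $\mathcal C\cap\Lambda_r(x)$ is connected to $\mathcal V$ inside $\Lambda_{L'}(x)$.

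Every site of $\mathcal V\cap\Lambda_{L'}(x)$ is in turn connected to $x$ inside $\Lambda_L(x)$, apart from two exceptions:

- A path from $x$ reaches $\partial\Lambda_L(x)$ and returns to $\Lambda_{L'}(x)$.
- The path from $w$ to $a$ visits $\Lambda_{L'}(0)$.

By the chain rule, these contribute $O_{L'}(L^{3-d}+g(w))\,g_\tau(w)$. We may therefore replace $F$ and $F'$ by functions of the zero sets of the two currents in $\Lambda_L(0)$ and in $\Lambda_L(w)$.

By (d), the configurations in these two boxes are asymptotically independent, and each current has a limiting law near each of its sources. Near $0$, the second current is asymptotically sourceless. To see this, let $S$ be a fixed finite set of edges and let $G_S$ be the two-point function with $S$ removed. Then
$$
\frac{\mathbf P^{wa}[n|_S=0]}{\mathbf P^\emptyset[n|_S=0]}=\frac{G_S(w,a)}{G(w,a)},\qquad 0\le G(w,a)-G_S(w,a)=O_S\big(g(w)g_\tau(a)\big),
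$$
by Lebowitz' inequality. The average of the ratio over $a$ is thus $1+O_S(g(w))$.

The same localization, with one path, shows that the limiting law near $0$ also computes $\mu[F]$. The claim follows on letting $L$, $L'$ and $r$ tend to infinity in this order. The approximating constants converge, because with $F=1$ they all approximate $\chi^{-1}\sum_w\mu[1_{w\in\mathcal C}F'(\mathcal C-w)]$. ∎

### 3.4 The resolvent without its pole

The mixing property (d) is only qualitative, and we now turn it into a sharp bound. The two-step scheme is modelled on the Lasota–Yorke method for transfer operators [14]. Put
$$
\omega_s(A,q)=\sum_{a\in A}[a-q]^{s-d}.
$$

**Proposition 4.** *Let $\|f\|\le1$ and $h=Rf-\nu(f)R\iota$. Uniformly in $\beta$,*
$$
|h(A,q)|\lesssim1+\omega_4(A,q),\tag{3.11}
$$
*and, for every site $v$,*
$$
h(A,v)=R^A(f^A-f)(\emptyset,v)+O(\omega_3(A,v)).\tag{3.12}
$$

*Proof.* Put $f^\perp=f-\nu(f)\iota$. Then $h=Rf^\perp$, and $h(\emptyset,v)=0$ at every site $v$. By (3.7), there is $K=K(d)$ such that
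$$
|h(A\cup E,q)-h(A,q)|\le K\omega_4(E,q)+K\sum_{a\in E}\sum_yg(y-a)^2\,Q(y),\tag{3.13}
$$
where
$$
Q(y)=\sum_{\gamma:q\to y}\rho_{A\cup E}(\gamma)\max_{y'\sim y}|h(A\cup\gamma,y')| .
$$
Note that $E$ does not enter the argument of $h$ in $Q$.

Let $N\ge0$ be the least number such that $|h|\le2K\omega_4+N(1+\omega_{5/2})$. It is finite because $|h|\lesssim\chi$. The chain rule and (2.5) give
$$
Q(y)\lesssim[y-q]^{3-d}+g(y-q)\big\{\omega_4(A,y)+N(1+\omega_{5/2}(A,y))\big\}.\tag{3.14}
$$

*Step 1: reduction to a fixed box.* Let $N_r$ be the maximum of $|h(A,q)|$ over states with $A\subset\Lambda_r(q)$. Take $A=\emptyset$ in (3.13). For each $\epsilon>0$ there is $r=r(\epsilon)$ such that
$$
Q(y)\le\epsilon[y-q]^{4-d}+\epsilon N[y-q]^{5/2-d}+O(N_r)\,g(y-q).
$$
For $|y-q|$ large, this follows from (3.14). For $|y-q|$ bounded, the paths inside $\Lambda_{r-1}(y)$ give the last term. By the chain rule, the paths that leave this box contribute at most a constant times
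$$
(1+N)\sum_{z\in\partial\Lambda_r}g(z)\,[z]^{3-d}\lesssim(1+N)\,r^{4-d}.
$$
Insert the bound on $Q$ into (3.13), with $\epsilon$ a small constant. This gives
$$
|h|\le N_r+2K\omega_4+\big(\tfrac12N+O(N_r)\big)\,\omega_{5/2}.
$$
Hence $N\lesssim N_r$, for some $r$ depending only on $d$.

*Step 2: the bound in the box.* Let $A\subset\Lambda_r(q)$. Choose $\beta_1<\beta$, and mark quantities at $\beta_1$ with the subscript 1. Then $\beta-\beta_1\lesssim1/\chi_1$, and
$$
h=R_1f^\perp+R_1(\mathcal L-\mathcal L_1)h .
$$
Put $h_L(X,z)=h(X\cap\Lambda_L(z),z)$. By (3.13) and (3.14),
$$
|h-h_L|(X,z)\lesssim(1+|X|)^2+N\sum_{a\in X\setminus\Lambda_L(z)}\sum_yg(y-a)^2g(y-z)\{1+\omega_{5/2}(X,y)\}.
$$

Take $X=A\cup\gamma$, and sum over $z$ and $\gamma:q\to z$ with the weights at $\beta_1$. The first term gives a constant $K(\beta_1)$. For the second term, the chain rule shows that

- the event $\{z+a\in X\}$ has total weight $\lesssim\chi_1g(a)$;
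- the event $\{z+a,\,z+c\in X\}$ has total weight $\lesssim\chi_1g(a)\{g(c)+g(c-a)\}$.

Since $g*[\cdot]^{5/2-d}$ is bounded, the second term gives at most a constant times $\chi_1N\sum_{|a|>L}g(a)^2\lesssim\chi_1N/L$. Therefore, both at $(A,q)$ and at $(\emptyset,0)$,
$$
h=R_1F+O\big(K(\beta_1)+N/L\big),\qquad F=(\mathcal L-\mathcal L_1)h_L .
$$
The function $h_L$ is local, so $\|F\|\le K(L)(1+N)/\chi_1$.

Lemma 2, summed over $y$, gives
$$
R_1F(A,q)=\phi_1(A,q)\,R_1F(\emptyset,0)+o(1)K(L)(1+N)\qquad\text{as }\beta_1\to\beta_c .
$$
Since $h(\emptyset,0)=0$, we obtain
$$
N\lesssim N_r\lesssim K(\beta_1)+N/L+o(1)K(L)(1+N).
$$
Fix $L$ large, and then $\beta_1$ close to $\beta_c$. The terms in $N$ on the right are absorbed, so $N\lesssim1$ for $\beta>\beta_1$. For $\beta\le\beta_1$ we use $|h|\lesssim\chi_1$. This proves (3.11).

For (3.12), apply (3.7) at $(\emptyset,v)$ with $E=A$. Now $Q(y)\lesssim[y-v]^{3-d}$, so the term containing $h$ is $O(\omega_3)$. The term containing $\iota^A-\iota$ is $O(\omega_2)$. ∎

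## 4 Analysis of the susceptibility

Let $\Theta$ equal $\tau^{-1/2}$ for $d=5$, $|\ln\tau|$ for $d=6$, and $1$ for $d\ge7$. Then $\sup_z(g_\tau*g_\tau*g_\tau)(z)\lesssim\Theta$. The remainders below are bounded by
$$
\Theta_0=\sum_cg_\tau(c)[c]^{3-d},
$$
which is $O(|\ln\tau|)$ for $d=5$ and $O(1)$ for $d\ge6$. In particular, $\Theta_0=o(\Theta)$ in five and six dimensions.

### 4.1 The second derivative

Put $\Phi(\mathcal C)=\sum_{v\sim0}\phi(\mathcal C,v)$. Summing (3.1) gives $P=\mu[\Phi]$. Expanding the factor $G_{\mathcal C}$ in clusters as well gives the symmetric form
$$
\dot\chi=\sum_{v\sim0}\ \sum_{\mathcal C\cap\mathcal C'=\emptyset}V,\qquad V=WW'e^{2I},\qquad I=\ln\frac{\zeta(\mathcal C\cup\mathcal C')}{\zeta(\mathcal C)\zeta(\mathcal C')} .\tag{4.1}
$$
Here $W=\sum_aW(\mathcal C;0,a)$, $W'=\sum_bW(\mathcal C';v,b)$, and $\sum_{\mathcal C'}V=W\chi_{\mathcal C}(v)$.

We may differentiate term by term, because $|\partial_\beta\ln V|\lesssim|\mathcal C|+|\mathcal C'|$ and $\mu[|\mathcal C|^2]$ is locally bounded in $\beta$. We have
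$$
\partial_\beta\ln V=\partial_\beta\ln(V/W)+\partial_\beta\ln(V/W')-2\dot I .
$$
By symmetry, the first two terms contribute equally to $\ddot\chi$, each giving $\chi\sum_v\mu[\dot\chi_{\mathcal C}(v)]$. Since $\dot P=\ddot\chi/\chi^2-2\dot\chi^2/\chi^3$, it follows that
$$
\dot P=2\mu[\dot\Phi]-2\chi^{-2}\sum_{v,\mathcal C,\mathcal C'}V\dot I .
$$

Switch off the edges touching $\mathcal C$ and those touching $\mathcal C'$ continuously. This writes $I$ as a double integral of covariances $\langle\sigma_e;\sigma_{e'}\rangle$, plus one term for each edge that touches both clusters. Lemma 1 gives
$$
|\dot I|\lesssim\sum_{c\in\mathcal C,\;c'\in\mathcal C'}[c-c']^{6-2d}.
$$
By (3.3), applied first with $\mathcal C$ removed, the $V$-weight of $\{c\in\mathcal C,\,c'\in\mathcal C'\}$ is at most $\chi^2G(c)G(c'-v)$. Hence
$$
\dot P=2\mu[\dot\Phi]+O(\Theta_0).\tag{4.2}
$$

Now put $f=\dot{\mathcal L}\phi$, so that $\|f\|\lesssim1$. From $\dot R=R\dot{\mathcal L}R$ we get
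$$
\nu(f)=P,\qquad\dot\phi=Rf-\nu(f)R\iota .
$$
Proposition 4 therefore applies to $\dot\phi$. Its remainder has mean $\mu[\omega_3(\mathcal C,v)]\lesssim\Theta_0$.

At a tip $y$, (3.5) gives
$$
f^{\mathcal C}-f=\dot{\mathcal L}(\phi^{\mathcal C}-\phi)+O\Big(\sum_{c\in\mathcal C}[c-y]^{6-2d}\Big),
$$
and this remainder also contributes $O(\Theta_0)$. Furthermore,
$$
\phi^{\mathcal C}-\phi=RS_{\mathcal C},\qquad S_{\mathcal C}=(\iota^{\mathcal C}-\iota)/\chi+(\mathcal L^{\mathcal C}-\mathcal L)\phi^{\mathcal C}.
$$
At a tip $w$ we have
$$
|S_{\mathcal C}|\lesssim\sum_{c\in\mathcal C}g(c-w)^2\lesssim1 .\tag{4.3}
$$
Adding a vertex $a$, either to the state or to $\mathcal C$, changes $S_{\mathcal C}$ by $O(g(a-w))$.

Combining these identities,
$$
\dot P=2\sum_{y,w}Y(y,w)+O(\Theta_0),\qquad
Y(y,w)=\sum_{v\sim0}\mu\Big[R^{\mathcal C}\big(1_y\,\dot{\mathcal L}R(1_wS_{\mathcal C})\big)(\emptyset,v)\Big].\tag{4.4}
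$$
By (4.3), $|Y(y,w)|\lesssim g_\tau(y)\,g_\tau(y-w)\,(G*g^2)(w)$. So, in every dimension $d\ge5$,
$$
|\dot P|\lesssim\Theta.\tag{4.5}
$$
Since $\Theta$ is integrable, $P$ has a limit $P_c$. We have $\chi^{-1}=\int_\beta^{\beta_c}P$, so (a) gives $P_c>0$. This recovers the existence of $\Gamma=1/(\beta_cP_c)$, first proved in [6].

### 4.2 The four-point coupling

Consider the translation-invariant function that agrees with $S_{\mathcal C}$ at tips above $w$. Its norm is $O(1)$. Let $s(\mathcal C,w)$ be the value of $\nu$ on this function.

By translation invariance, $s(\mathcal C,w)=s(\mathcal C-w,0)$ and $\sum_yR(1_wS_{\mathcal C})(\emptyset,y)=\chi\,s(\mathcal C,w)$. Summing (3.2) gives the exact formula
$$
\chi_4=2\chi^2\sum_y\mu[\phi(\mathcal C,y)-1]=2\chi^3\sum_w\mu[s(\mathcal C,w)].\tag{4.6}
$$

Let $J$ be the indicator that $\mathcal C$ meets $\Lambda_\ell(w)$. Order the sites of $\Lambda_\ell$, and split $J$ according to the first $z$ with $w+z\in\mathcal C$. For fixed $\mathcal C$ and $w$, $s(\mathcal C,w)$ converges as $\tau\to0$, by Lemma 2. Lemma 3 and (3.9) therefore give a constant $s_\ell$ such that
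$$
\mu[F\,J\,s(\mathcal C,w)]=G(w)\,\mu[F]\,s_\ell+o(1)\,g_\tau(w)\qquad\text{for }F=1\text{ and }F=\Phi.\tag{4.7}
$$
By (4.3), inserting $J$ changes $\sum_w\mu[s]$ by $O(\ell^{4-d}\chi)$, and changes $\sum_{y,w}Y$ by $O(\ell^{4-d}\Theta)$.

With $F=1$, (4.6) and (4.7) give
$$
\limsup_{\tau\to0}|\chi_4/\chi^4-2s_\ell|\lesssim\ell^{4-d}.
$$
So the limit $u$ exists, and $2s_\ell\to-u$.

To see that $u>0$, recall that by the Lee–Yang theorem the finite-volume partition function is proportional to a product $\prod_j(1+H^2/\theta_j^2)$ with real $\theta_j$. This implies $M\ge\chi H+\chi_4H^3/6$. Take $H=K\chi^{-3/2}$ with $K$ a large constant. Then (c) gives $-\chi_4\gtrsim\chi^4$.

It remains to evaluate $Y$ with $J$ inserted, which we call $Y_\ell$. We work from the inside out.

1. Let $\gamma$ be the path from $v$ to $y$ generated by $R^{\mathcal C}$, and let $q'$ be the next vertex. By Lemma 2 and (3.9), replace $R(1_wS_{\mathcal C})(\gamma,q')$ by $G(y-w)\,s(\mathcal C,w)\,\phi(\gamma,q')$. The operator $\dot{\mathcal L}$ then turns $\phi$ into $f$.

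2. The quantity $R^{\mathcal C}(1_yf)(\emptyset,v)$ differs from $R(1_yf)(\mathcal C,v)$ by $O(g_\tau(y)\,\omega_2(\mathcal C,y))$. By Lemma 2 and (3.9), replace it by $G(y)\,\phi(\mathcal C,v)\,P$.

3. The sum over $v$ leaves $\mu[\Phi\,J\,s(\mathcal C,w)]$. By (4.7), replace this by $G(w)Ps_\ell$.

The errors (3.10) are summed with the chain rule in step 1 and with (3.4) in step 2. In both steps we use $J\le\sum_{z\in\Lambda_\ell}1_{w+z\in\mathcal C}$. The total error is $g_\tau(y)g_\tau(y-w)g_\tau(w)$ times
$$
o(1)+O_\ell\big(r^{4-d}+[y]^{4-d}+[w]^{4-d}+[y-w]^{4-d}\big).
$$
Since $r$ is arbitrary,
$$
Y_\ell(y,w)=s_\ell P^2\,G(y)G(y-w)G(w)+o(1)\,g_\tau(y)g_\tau(y-w)g_\tau(w)
$$
as $\tau\to0$ and $|y|,|w|,|y-w|\to\infty$. The terms in which one of these three distances is bounded sum to $O(1)$. Summing over $y$ and $w$, and then letting $\ell\to\infty$, we obtain
$$
\partial_\beta^2\chi^{-1}=-\dot P=uP^2\mathcal T+o(\Theta)\qquad(d=5,6).\tag{4.8}
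$$

### 4.3 The structure factor

To evaluate $\mathcal T$ we need the scaling form of $\hat G$. We first show that
$$
\partial_\beta\hat G(k)=P\hat G(k)^2+O(\chi^{23/12})\qquad\text{for }|k|\le\chi^{-1/3}.\tag{4.9}
$$

Let $\psi(A,q)=\chi^{-1}\sum_ye^{ik\cdot(y-q)}R(1_y\iota)(A,q)$. Then $\|\psi\|\lesssim1$ by (3.8), and $(1-\mathcal L)\psi=O(\chi^{-1/3})$. Choose $\beta_1$ with $\chi_1=\chi^{1/6}$, so that
$$
\psi=R_1(\mathcal L-\mathcal L_1)\psi+O(\chi^{-1/6}).
$$
Since $\|(\mathcal L-\mathcal L_1)\psi\|\lesssim\chi^{-1/6}$, the bound (3.11) at $\beta_1$ gives
$$
\psi=\phi_1\,\hat G(k)/\chi+O\big(\chi^{-1/6}(1+\omega_4)\big).
$$
The case $k=0$ allows us to replace $\phi_1$ by $\phi$.

Apply this to $\mathcal C\cap\Lambda_L$ with $L=\chi^{1/12}$. For $v\sim0$ we have $\mu[\omega_4(\mathcal C\cap\Lambda_L,v)]\lesssim L$ and $\mu[\omega_2(\mathcal C\setminus\Lambda_L,v)]\lesssim1/L$. Hence
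$$
\mu\big[\,|\psi(\mathcal C,v)-\phi(\mathcal C,v)\hat G(k)/\chi|\,\big]\lesssim\chi^{-1/12}.
$$

The derivative $\partial_\beta\hat G$ is the sum (4.1) with the factor $e^{ik\cdot(b-a)}$ inserted. Summing over $b$ and $\mathcal C'$ first, the last estimate replaces $e^{ik\cdot b}$ by $\hat G/\chi$ at a cost $O(\chi^{23/12})$. Summing over $a$ and $\mathcal C$ first then does the same for $e^{-ik\cdot a}$. What remains is $(\hat G/\chi)^2\dot\chi$, which proves (4.9).

Put $D=\hat G(k)^{-1}-\chi^{-1}$ and $\kappa_\beta=\xi^2/\chi$. By (b), $\kappa_\beta\lesssim1$, and Taylor expansion gives
$$
D=\kappa_\beta|k|^2+O(\chi|k|^4)\qquad\text{when }\chi|k|^2\text{ is small.}\tag{4.10}
$$
By (4.9), $\dot D=O(\chi^{-1/12}(1+\chi D)^2)$.

Fix a small $k$ and let $\eta=1/30$. Consider the interval of $\beta$ on which $|k|^{-2+\eta}\le\chi\le|k|^{-2-\eta}$, and call its lower end $\beta_2$. Its length is $O(|k|^{2-\eta})$. As long as $D=O(|k|^2)$, the change in $D$ along this interval is
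$$
O\big(|k|^{2+(2-\eta)/12-3\eta}\big)=o(|k|^{2+\eta}).
$$
By continuity, $D=\kappa_{\beta_2}|k|^2+O(|k|^{2+\eta})$ on the whole interval.

Comparison with (4.10) shows that $\kappa_\beta-\kappa_{\beta_2}=O(\chi(\beta_2)^{-\eta/2})$ whenever $\chi(\beta_2)\le\chi(\beta)\le2\chi(\beta_2)$. Summing over dyadic values of $\chi$ shows that $\kappa_\beta$ has a limit $\kappa$. Consequently,
$$
\chi^{-1}\hat G(k/\sqrt\chi)\longrightarrow\frac1{1+\kappa|k|^2}\qquad(k\in\mathbb R^d).\tag{4.11}
$$
The infrared bound in (a) forces $\kappa>0$. Thus $\xi_0$ exists, and $\xi_0^2=\kappa\Gamma$.

In the rest of this section, put $\delta=\tau/\Gamma=P_c(\beta_c-\beta)$. Then $\chi^{-1}\sim\delta$ and $d\chi^{-1}/d\delta\to1$. For $d=5,6$, equation (4.8) reads
$$
\frac{d^2\chi^{-1}}{d\delta^2}=u\mathcal T+o(\Theta).\tag{4.12}
$$

### 4.4 Five-dimensional case

We have $\mathcal T=\int\hat G^3\,d^dk/(2\pi)^d$ and $0\le\hat G\lesssim\min(\chi,|k|^{-2})$. By (4.11) and dominated convergence,
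$$
\mathcal T\sim\chi^{1/2}\int_{\mathbb R^5}\frac{d^5k}{(2\pi)^5}\,\frac1{(1+\kappa|k|^2)^3}=\frac{\chi^{1/2}}{64\pi^2\kappa^{5/2}} .
$$
So $\mathcal T\asymp\Theta$, and (2.4) follows from (4.8). Integrating (4.12) twice gives
$$
\chi^{-1}=\delta+(1+o(1))\,\frac{u}{48\pi^2\kappa^{5/2}}\,\delta^{3/2}.
$$
Inverting this, and substituting $\delta=\tau/\Gamma$ and $\kappa=\xi_0^2/\Gamma$, gives (2.1).

### 4.5 Six-dimensional case

Here all scales contribute to $\mathcal T$, so we work with its derivative,
$$
\dot{\mathcal T}=3\int\hat G^2\,\partial_\beta\hat G\,\frac{d^6k}{(2\pi)^6}.
$$
Lebowitz' inequality gives $0\le\dot G\lesssim g_\tau*g_\tau$, so $\|\dot G\|_2\lesssim\chi^{1/2}$. By the Cauchy–Schwarz inequality and the infrared bound, the region $|k|>K\chi^{-1/2}$ contributes $O(\chi/K)$.

On the remaining region we use (4.9) and (4.11). Letting $K\to\infty$,
$$
\dot{\mathcal T}\sim3P\chi\int_{\mathbb R^6}\frac{d^6k}{(2\pi)^6}\,\frac1{(1+\kappa|k|^2)^4}=\frac{1}{128\pi^3\kappa^3}\,\frac{\dot\chi}{\chi}.
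$$
Thus $\mathcal T\sim\ln\chi/(128\pi^3\kappa^3)$, and (2.4) follows again. Integrating (4.12) twice gives
$$
\chi^{-1}=\delta+(1+o(1))\,\frac{u}{256\pi^3\kappa^3}\,\delta^2\ln(1/\delta).
$$
Inverting this gives (2.2).

### 4.6 Seven and more dimensions

For $d\ge7$, (4.5) says that $\dot P$ is bounded. Hence $\chi^{-1}=\delta+O(\delta^2)$, which is (2.3). This completes the proof of the Theorem. ∎

## 5 Conclusions

We have proved that the nearest-neighbour Ising susceptibility has a square-root correction in five dimensions and a logarithmic correction in six, and that neither amplitude vanishes. Above six dimensions, no correction exceeds the order of the first analytic one.

The ratio $B/(\Gamma\lambda_0)$ equals $-1/(48\pi^2)$ for $d=5$ and $1/(256\pi^3)$ for $d=6$. These signs agree with the fitted values $B=-0.310(8)$ and $B=0.0571(27)$ of [4]. Those fits cover wide temperature ranges, so they need not equal the asymptotic amplitudes. Equations (2.1) and (2.2) allow the asymptotic amplitudes to be computed from $\Gamma$, $\xi_0$ and $u$ alone. By (2.4), $\chi^{-1}$ is also strictly convex in $\beta$ just below $\beta_c$ in both dimensions.

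We have not determined the next terms in the expansion. In particular, for $d\ge7$ we have shown that the remainder is bounded, but not that it converges to a constant.

## References

[1] F. J. Wegner, Phys. Rev. B **5** (1972) 4529.

[2] A. J. Guttmann, J. Phys. A **14** (1981) 233.

[3] P. Butera and M. Pernici, arXiv:1112.5274 and arXiv:1209.3592.

[4] B. Berche, C. Chatelain, C. Dhall, R. Kenna, R. Low and J.-C. Walter, *Extended scaling in high dimensions*, arXiv:0807.2546.

[5] M. Aizenman, Commun. Math. Phys. **86** (1982) 1.

[6] R. Panis, *The incipient infinite cluster of the FK-Ising model in dimensions $d\ge3$ and the susceptibility of the high-dimensional Ising model*, arXiv:2406.15243.

[7] A. Sakai, Commun. Math. Phys. **272** (2007) 283; **392** (2022) 783.

[8] T. Hara and G. Slade, Commun. Math. Phys. **147** (1992) 101.

[9] J. Fröhlich, B. Simon and T. Spencer, Commun. Math. Phys. **50** (1976) 79.

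[10] H. Duminil-Copin and R. Panis, *New lower bounds for the (near) critical Ising and $\varphi^4$ models' two-point functions*, arXiv:2404.05700.

[11] M. Aizenman and R. Fernández, J. Stat. Phys. **44** (1986) 393.

[12] M. Aizenman and H. Duminil-Copin, Ann. Math. **194** (2021) 163.

[13] M. E. Fisher, J. Math. Phys. **7** (1966) 1776.

[14] A. Lasota and J. A. Yorke, Trans. Amer. Math. Soc. **186** (1973) 481.
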